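\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\epsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title{Online Combinatorial Allocations with One Sample\\ and Multiple Copies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online combinatorial allocation, $n$ buyers with random valuations over $m$ items arrive one at a time, and each must be served on arrival. D\"utting, Kesselheim, Lucier, Reiffenh\"auser, and Singla showed that one sample per buyer suffices for an $O(1)$-competitive algorithm when valuations are submodular or XOS. The optimal constant, $2$, was obtained recently. We ask how the guarantee improves when every item has at least $k$ copies.

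Our main result is a polynomial-time single-sample algorithm that is $(1+O(1/\sqrt k))$-competitive for XOS buyers. The bound does not depend on $n$ or $m$, and the rate is optimal even for one item and known distributions. It holds in the Game of Googol model, against an adversary who chooses the arrival order after seeing the samples, the valuations, and the algorithm's coins. More generally, for valuations with complementarities of size at most $d$ (MPH-$d$), we lose an $O(\sqrt{(1+\ln d)/k})$ fraction of the welfare, and this rate is also optimal. The proof bounds the excess demand for an item in proportion to the demand at each value level, which avoids a union bound over items.
\end{abstract}

\section{Introduction}

Prophet inequalities compare an online allocation with the best allocation in hindsight. For buyers with independent XOS valuations, Feldman, Gravin, and Lucier \cite{FGL15} obtain the tight factor $2$ from full knowledge of the distributions. D\"utting et al.~\cite{DKLRS24} showed that a single sample from each distribution already gives a constant factor, namely $576$. Chawla and Dang \cite{CD26a} improved it to $6\sqrt3$. Two recent papers \cite{KN26,Opt26} reach the factor $2$ when the arrival order does not depend on the realizations.

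The factor $2$ is tight because an item may have only one copy. For a single item with $k$ copies, the optimal ratio is $1+\Theta(1/\sqrt k)$ \cite{HKS07,Ala14}, and one sample suffices to attain this rate \cite{AKW14}. With many items and one sample, the results above give a factor of at best $2$, however large $k$ is. Algorithms for general resource allocation do approach ratio $1$ \cite{GSW25,FSW26}. But at that level of generality the supply has to grow with the number of items, even when the distributions are known. This leads to our question.

\begin{quote}
\emph{With one sample per buyer and $k$ copies per item, can XOS buyers be served at the same asymptotic rate as buyers of a single item, however many items there are?}
\end{quote}

We make two contributions.
\begin{enumerate}
\item \emph{XOS buyers:} The answer is yes. One sample gives the optimal rate $1+O(1/\sqrt k)$, in every arrival order.
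\item \emph{Complementarities:} The loss is governed by the size $d$ of the complementarities, and not by the number of items or the size of the bundles. We determine it up to a constant factor once $k$ exceeds a constant multiple of $1+\ln d$.
\end{enumerate}

\subsection{Thresholds and Scaled Programs}

We first recall two ideas that work in simpler settings.

\para{Sample Thresholds.} For a single item, the number of real values above any level is close to the number of sample values above it. The sample therefore indicates how many copies to keep for high values \cite{AKW14,RWW20}. The argument uses only that each buyer's sample and real value can be exchanged.

\para{Scaled Programs.} When buyers arrive in random order, one can solve the offline program on the first $u$ buyers with a $u/n$ fraction of the supply, and follow it for the $u$-th buyer \cite{KRTV14}. The first $u$ buyers are symmetric, so the last of them uses at most her fair share of each item in expectation.

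\medskip
We use scaled programs on randomly ordered \emph{samples} to choose bundles, and sample thresholds to decide which items of these bundles are handed out.

\subsection{Online Combinatorial Allocation with Multiple Copies}

\begin{theorem}\label{thm:xos}
Suppose every item has at least $k\ge1$ copies and valuations are XOS. Given one sample per buyer, there is a $(1+O(1/\sqrt k))$-competitive online algorithm. It runs in polynomial time with demand and XOS oracles, and the guarantee holds for all arrival orders simultaneously.
\end{theorem}

The case $k=1$ is the single-sample theorem of \cite{DKLRS24}. The new content is the behavior as $k$ grows, which follows from a more general statement. Write
\[L=1+\ln d,\]
and recall that MPH-$1$ is the class of XOS valuations.

\begin{theorem}\label{thm:mph}
For MPH-$d$ valuations and at least $k$ copies per item, a single sample suffices to obtain a $1-O(\sqrt{L/k})$ fraction of the expected optimum. For $k\ge20L$, no online algorithm guarantees more than a $1-\Omega(\sqrt{L/k})$ fraction, even if it knows the distributions and the order.
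\end{theorem}

We prove the positive result in the Game of Googol model and against the fractional optimum (Theorem~\ref{thm:main}). It also yields a near-optimal version of the order-oblivious secretary result of \cite{DKLRS24}.

\begin{corollary}\label{cor:sec}
For MPH-$d$ valuations and at least $k$ copies per item, there is an order-oblivious secretary algorithm that obtains a $1-O((L/k)^{1/3})$ fraction of the optimum.
\end{corollary}

\para{Limitations of Prior Approaches.} The algorithms of \cite{DKLRS24,CD26a} choose bundles greedily and withhold a constant fraction of the buyers for training. Both steps cost a constant factor at any supply. The algorithm of \cite{KN26} controls the \emph{expected} demand for an item, whereas a ratio near $1$ calls for concentration. It recomputes an optimum whenever a valuation is revealed, and one buyer can change the bundles of many others, so concentration is not automatic.

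It is also not enough that each item is rarely overdemanded. When $m$ is huge, the sample badly underestimates the demand for some items. A buyer with many equally good bundles may then be assigned exactly those items, and she may carry most of the welfare. Ruling out such items by a union bound costs a factor $\log m$ in the supply.

\para{Serving the Training Buyers.} We order the buyers randomly, independently of their arrival, and cut the order into blocks of doubling size. Each block receives a proportional share of the copies and is trained on the samples of the earlier blocks. Within a block, samples and real valuations remain exchangeable. The training buyers are served in their own blocks, so almost nobody is withheld.

\para{Excess Demand at Every Level.} Each tentative bundle places bids on its items. Fix an item and a value level. We show that the expected number of bids above this level in excess of the supply is a small fraction \emph{of the expected number of bids above this level} (Lemma~\ref{lem:excess}). This proportional bound is the main step. It can be integrated over levels and summed over items, regardless of where the welfare is concentrated.

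\para{Quotas by Rank.} Within a block, each item sorts the real bids into classes by their rank among the sample bids, and gives each class its own quota. Low bids then cannot use up the copies meant for high bids, whatever the order. Quotas with geometrically varying margins avoid the $\sqrt{\log k}$ factor that a single threshold would cost.

\subsection{Further Related Work}

\noindent\textbf{Prophet Inequalities with Few Samples.} This line of work began with \cite{AKW14}, whose algorithm for one item with $k$ copies is the closest precursor of our quota rule. The closest work on XOS buyers is \cite{DKLRS24,CD26a,KN26,Opt26}. From \cite{DKLRS24,CD26a} we take the use of separate samples for choosing bundles and for setting thresholds, and the comparison of real bids with training bids made in the same state. Chawla and Dang also obtain a constant factor for subadditive buyers \cite{CD26b}. Rubinstein and Singla \cite{RS26} give truthful mechanisms for XOS buyers from $O(\log\log m)$ samples.

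\para{Large Supply.} Scaled programs and a logarithmic dependence on column sparsity appear in the random-order algorithm of \cite{KRTV14}. Doubling blocks go back to \cite{Kle05,AWY14}, and our lower bound adapts the construction of \cite{AWY14}. Ghuge, Singla, and Wang \cite{GSW25} and Faw, Singla, and Wang \cite{FSW26} give near-optimal single-sample algorithms for general resource allocation. We know the latter paper only through the summary in \cite{CD26b}. Our bound for arbitrary valuations ($d=m$) may overlap with it, and we claim no priority for that case. By Theorem~\ref{thm:mph}, a guarantee that is stated for arbitrary valuations cannot be independent of $m$, as Theorem~\ref{thm:xos} is.

\section{Preliminaries}

\noindent\textbf{Online Combinatorial Allocation.} There are $n$ buyers and $m$ items. Item $j$ has $k_j\ge k$ copies, and $\bk=(k_1,\dots,k_m)$. Buyer $i$ has a normalized monotone valuation $v_i:2^{[m]}\to\mathbb R_+$. On arrival she reveals her identity and valuation, and irrevocably receives a set of items, one copy of each. An algorithm is $\alpha$-competitive if its expected welfare $\E[\ALG]$ is at least $\E[\OPT]/\alpha$.

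\para{Game of Googol.} An adversary fixes two valuations, called \emph{faces}, for each buyer. An independent fair coin makes one face the sample $s_i$ and the other the real valuation $v_i$. The algorithm sees all samples at the start. The arrival order may depend on all coins, including those of the algorithm. A guarantee in this model implies the same guarantee for one independent sample per distribution, by conditioning on the pairs of draws.

\para{Classes of Valuations.} We need only the following property. For each bundle $B$ there are \emph{scores} $a_j(v,B)\ge0$, $j\in B$, such that
\begin{equation}\label{eq:scores}
v(S)\ \ge\ v(B)-\sum_{j\in B\setminus S}a_j(v,B)\quad\text{for all }S\subseteq B,
\qquad
\sum_{j\in B}a_j(v,B)\ \le\ d\cdot v(B).
\end{equation}
An XOS valuation is a maximum of nonnegative additive functions. The function that attains the maximum on $B$ gives \eqref{eq:scores} with $d=1$, and an XOS oracle returns it. An MPH-$d$ valuation \cite{FFIILS15} is a maximum of functions $S\mapsto\sum_{e\subseteq S}\omega_e$, where $\omega_e\ge0$ and $e$ ranges over nonempty sets of at most $d$ items. Taking the function that attains the maximum on $B$, and $a_j=\sum_{e\subseteq B:\,j\in e}\omega_e$, gives \eqref{eq:scores}. Every valuation satisfies \eqref{eq:scores} with $d=m$.

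\para{The Configuration LP.} For a set $U$ of buyers and capacities $\mathbf c$, let $\LP(\bv_U;\mathbf c)$ be the value of
\[
\max\ \sum_{i\in U}\sum_B x_{i,B}\,v_i(B)\quad\text{s.t.}\quad \sum_B x_{i,B}\le1\ \ \forall i,\qquad \sum_{i\in U}\sum_{B\ni j}x_{i,B}\le c_j\ \ \forall j,\qquad x\ge0 .
\]
Clearly $\LP(\bv;\bk)\ge\OPT$. The program can be solved in polynomial time with demand queries \cite{DNS05}. We fix one optimal solution for each input. It depends on the identities and valuations in $U$, but not on any ordering of $U$.

\para{Concentration.} We use two results of Hoeffding \cite{Hoe63}. A sum of at most $s$ independent uniform signs is at least $x>0$ with probability at most $e^{-x^2/(2s)}$. The moment generating function of a sum sampled without replacement is at most that of the sum sampled with replacement. We also use
\begin{equation}\label{eq:mgf}
\E[e^{\sigma X}]\le \exp\big((e^\sigma-1)\E[X]\big)\qquad\text{for }X\in[0,1],\ \sigma\in\mathbb R,
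\end{equation}
and the inequalities $e^x\le1+x+x^2$ for $x\in[0,1]$ and $e^L-1\ge d$.

\section{Online Combinatorial Allocation with a Single Sample}

This section proves the following theorem. We have not optimized the constant.

\begin{theorem}\label{thm:main}
Suppose all faces satisfy \eqref{eq:scores} and every item has at least $k$ copies. In the Game of Googol model, there is an online algorithm with
\[\E[\ALG]\ \ge\ \Big(1-1210\sqrt{L/k}\Big)\,\E[\LP(\bv;\bk)] .\]
\end{theorem}

If $k\ge n$, every buyer can receive every item. So assume $k<n$. By adding buyers whose faces are both zero, assume also that $n$ is a power of two.

\subsection{The Algorithm and Proof Overview}

Let $\pi$ be a uniformly random ordering of the buyers. For $h\in\{1,2,4,\dots,n/2\}$, \emph{block $h$} consists of $\pi(h+1),\dots,\pi(2h)$. Its parameters are
\[
\eps=\eps_h=\sqrt{\frac{Ln}{kh}},\qquad \beta=1-27\eps,\qquad K_j=\frac{k_jh}{n}.
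\]
Note that $\eps^2K_j\ge L$. The block is \emph{active} if $\eps\le1/500$.

\para{Bids.} Let $1\le u\le h$, and let $f$ be a face of a buyer $i\notin\{\pi(1),\dots,\pi(u-1)\}$. To \emph{evaluate $f$ at step $u$}, solve the configuration LP for the samples of $\pi(1),\dots,\pi(u-1)$ together with $f$, using capacities $\beta u\bk/n$. With fresh randomness, draw a bundle $B$ with probability $x_{i,B}$, and the empty bundle with the remaining probability. The face bids $a_j(f,B)$ on each $j\in B$ for which this score is positive.

Bids on an item are ordered by value. Ties between different buyers are broken by index, and a tie between the two faces of one buyer is broken by a fair coin.

\para{Quotas.} Fix an active block and an item, and write $K=K_j$. Let
\[\rho=(1-13\eps)K,\qquad w=4\eps K,\]
and let $T$ be the largest integer with $8^T\le\rho/w$. Define
\[
\rho_t=\lceil\rho/16^t\rceil,\quad w_t=\lceil w/2^t\rceil\quad(0\le t\le T),\qquad \rho_{T+1}=w_{T+1}=0 .
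\]
The \emph{rank} of a real bid is the number of sample bids above it, counting only bids of this block on this item. The bid is in \emph{class $t$} if its rank lies in $[\rho_{t+1},\rho_t)$. Class $t$ has quota
\[Q_t=\rho_t-\rho_{t+1}+w_t+w_{t+1}.\]

\medskip\hrule\smallskip
\noindent\textbf{Block Algorithm.}
\begin{enumerate}
\item Draw $\pi$. For each active block $h$ and each $u\le h$, evaluate the sample of $\pi(h+u)$ at step $u$. This gives the \emph{sample bids} of the block.
\item When buyer $\pi(h+u)$ of an active block arrives, evaluate her real valuation at step $u$. This gives her tentative bundle and her \emph{real bids}.
\item Accept each real bid whose rank is below $\rho_0$ and whose class has not yet filled its quota. The buyer receives the items on which her bids are accepted.
\end{enumerate}
Buyers outside the active blocks receive nothing.
\smallskip\hrule\medskip

\noindent\textbf{Proof Overview.} Fix an active block. Let $W$ be the expected total value of the tentative bundles of its real valuations. For an item $j$ and a level $\ell\ge0$, let $N_j(\ell)$ be the number of bids on $j$ in the block, sample or real, that exceed $\ell$. Let $R_j(\ell)$ be the maximum, over all arrival orders, of the number of rejected real bids on $j$ that exceed $\ell$.

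The first lemma says that the tentative bundles have almost the right value.

\begin{lemma}\label{lem:value}
$W\ge\beta(1-8\eps)\frac hn\,\E[\LP(\bv;\bk)]$.
\end{lemma}

The second is the proportional bound on excess demand.

\begin{lemma}\label{lem:excess}
For all $j$ and $\ell$, we have $\E\big[(N_j(\ell)-2(1-16\eps)K_j)^+\big]\le\frac{3\eps}{d}\,\E[N_j(\ell)]$.
\end{lemma}

The third says that the quotas reject little more than this excess.

\begin{lemma}\label{lem:quota}
The quotas of item $j$ sum to at most $K_j$. For all $\ell$,
\[\E[R_j(\ell)]\ \le\ \E\big[(N_j(\ell)-2(1-16\eps)K_j)^+\big]+\frac{20\eps}{d}\,\E[N_j(\ell)] .\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The allocation is feasible by Lemma~\ref{lem:quota}, since $\sum_h h/n<1$.

Consider an active block. By \eqref{eq:scores}, its welfare is at least the value of its tentative bundles minus the sum of its rejected bids. In every order, this sum is at most $\sum_j\int_0^\infty R_j(\ell)\,d\ell$. On the other hand, $\sum_j\int_0^\infty N_j(\ell)\,d\ell$ is the sum of all bids in the block. Samples and real valuations are evaluated in the same way, so by \eqref{eq:scores} this sum has expectation at most $2dW$.

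By Lemmas~\ref{lem:excess} and~\ref{lem:quota}, the expected loss is at most $(23\eps/d)\cdot2dW=46\eps W$. By Lemma~\ref{lem:value}, the expected welfare of the block is at least
\[(1-46\eps)(1-27\eps)(1-8\eps)\tfrac hn\,\E[\LP(\bv;\bk)]\ \ge\ (1-500\eps_h)\tfrac hn\,\E[\LP(\bv;\bk)] .\]
The last expression is negative for an inactive block, so it is a lower bound for every block. Finally,
\[
\sum_h\frac hn=1-\frac1n\ge1-\sqrt{L/k},\qquad
\sum_h\frac hn\,\eps_h=\sqrt{L/k}\,\sum_h\sqrt{h/n}\le(1+\sqrt2)\sqrt{L/k}.
\]
Since $1+500(1+\sqrt2)<1210$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
For $k\ge2420^2$, Theorem~\ref{thm:main} with $d=1$ gives ratio at most $1+2420/\sqrt k$. The algorithm solves at most $2n$ configuration LPs and makes at most $2n$ XOS queries. (Rounding each $\eps_h$ up to a nearby rational changes only the constant.) For smaller $k$ any constant ratio suffices, and Proposition~\ref{prop:small} provides one.
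\end{proof}

\subsection{An Overshoot Inequality}

A Chernoff bound would give an additive error that does not shrink when bids are rare. We use the following form instead, in which the error is proportional to the drift.

\begin{lemma}\label{lem:over}
Let $D$ be a bounded random variable with $\E[e^{\sigma D}]\le1$ for some $\sigma>0$. If $\sigma b\ge L$, then $\E[(D-b)^+]\le-\E[D]/d$.
\end{lemma}

\begin{proof}
The function $\psi(x)=e^{\sigma x}-1-\sigma x$ is convex and nonnegative. Hence $\psi(x)\ge\psi'(b)(x-b)^+$, where $\psi'(b)=\sigma(e^{\sigma b}-1)\ge\sigma d$. The hypothesis gives $\E[\psi(D)]\le-\sigma\E[D]$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:value}: Subsampling the Buyers}

\begin{claim*}\end{claim*}
\begin{lemma}\label{lem:sub}
Fix a profile $\bv$ and $p,\beta\in(0,1]$. Let $U$ be a uniformly random set of $pn$ buyers, or let it contain each buyer independently with probability $p$. With $\delta=\sqrt{L/(pk)}$,
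\[\E[\LP(\bv_U;\beta p\bk)]\ \ge\ \beta p\,(1-4\delta)\,\LP(\bv;\bk).\]
\end{lemma}

\begin{proof}
We may assume $\delta\le1/4$. Let $x$ be optimal for $\LP(\bv;\bk)$, and set
\[
y_{ij}=\sum_{B\ni j}x_{i,B},\qquad \Lambda_j=\sum_{i\in U}y_{ij},\qquad \mu_j=pk_j,\qquad
\phi_j=\Big(1-\frac{(1+3\delta)\mu_j}{\Lambda_j}\Big)^+,
\]
with $\phi_j=0$ if $\Lambda_j=0$. Let each $i\in U$ take bundle $B$ with probability $\beta x_{i,B}/(1+3\delta)$, and then delete each item $j$ from it independently with probability $\phi_j$. The resulting distributions form an LP solution whose load on $j$ is at most $\beta\mu_j$.

Condition on $i\in U$, and let $H=\Lambda_j-y_{ij}$. Every other buyer is in $U$ with probability at most $p$, so $\E[H]\le\mu_j$. By \eqref{eq:mgf}, and Hoeffding's comparison in the fixed-size case, $D=H-(1+\delta)\E[H]$ satisfies $\E[e^{\delta D}]\le1$. Since $y_{ij}\le1\le\delta\mu_j$,
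\[
\phi_j\ \le\ \frac{(\Lambda_j-(1+3\delta)\mu_j)^+}{\mu_j}\ \le\ \frac{(D-\delta\mu_j)^+}{\mu_j}.
\]
As $\delta^2\mu_j\ge L$, Lemma~\ref{lem:over} gives $\E[\phi_j\mid i\in U]\le\delta/d$. By \eqref{eq:scores}, the deletions therefore cost at most $\delta\,v_i(B)$ in expectation. The expected value of the solution is at least $\beta p\frac{1-\delta}{1+3\delta}\LP(\bv;\bk)$, and $\frac{1-\delta}{1+3\delta}\ge1-4\delta$.
\end{proof}

The LP that evaluates the real valuation of $\pi(h+u)$ involves a uniformly random set of $u$ buyers, each with an independent uniform face. It is thus distributed as the LP on $u$ random buyers of the real profile. Given this LP, the evaluated buyer is uniform among its $u$ buyers. By Lemma~\ref{lem:sub} with $p=u/n$, her tentative bundle has expected value at least
\[\frac\beta n\Big(1-4\sqrt{\frac{Ln}{ku}}\Big)\E[\LP(\bv;\bk)].\]
Summing over $u\le h$ and using $\sum_{u\le h}u^{-1/2}\le2\sqrt h$ proves Lemma~\ref{lem:value}.\qed

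\subsection{Proof of Lemma~\ref{lem:excess}: Two Martingales}

Fix $j$ and $\ell$, and write $N=N_j(\ell)$ and $K=K_j$. Let $y_u(f)$ be the probability that face $f$, evaluated at step $u$, bids more than $\ell$ on $j$. We compare $N/2$ with
\[Y=\sum_{u=1}^hY_u,\qquad Y_u=y_u(s_{\pi(u)}).\]
Thus $Y_u$ describes what the $u$-th \emph{training} sample would bid at step $u$.

\para{Training Bids versus Capacity.} Condition on the samples, and let $\mathcal G_u$ be generated by $\pi(u+1),\dots,\pi(n)$. This determines the set of the first $u$ buyers, and hence the LP solution that defines $Y_u$. Given $\mathcal G_u$, buyer $\pi(u)$ is uniform in this set. The capacity constraint of $j$ gives
\[A_u:=\E[Y_u\mid\mathcal G_u]\le\frac1u\cdot\frac{\beta uk_j}{n},\qquad\text{so}\qquad A:=\sum_{u=1}^hA_u\le\beta K.\]
By \eqref{eq:mgf}, $\E[e^{\eps(Y_u-(1+\eps)A_u)}\mid\mathcal G_u]\le1$. The variables $Y_{u'}$ and $A_{u'}$ with $u'>u$ are $\mathcal G_u$-measurable. Conditioning on $\mathcal G_1,\mathcal G_2,\dots$ in turn shows that $D_1=Y-(1+\eps)A$ satisfies $\E[e^{\eps D_1}]\le1$. Also $\E[A]=\E[Y]$. Since $\eps^2K\ge L$, Lemma~\ref{lem:over} gives
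\begin{equation}\label{eq:back}
\E[(D_1-\eps K)^+]\le\frac\eps d\,\E[Y].
\end{equation}

\para{Block Bids versus Training Bids.} Now drop the conditioning on the samples, and condition instead on the unordered pairs $\{\pi(u),\pi(h+u)\}$ for $u\le h$. For $u=1,\dots,h$ in turn, reveal which member of the pair is $\pi(u)$, the face coins of both members, and the bids of both faces of $\pi(h+u)$.

Let $X_u\in[0,1]$ be half the number of these bids on $j$ that exceed $\ell$, so that $N/2=\sum_uX_u$. The function $y_u$ is determined before pair $u$ is revealed. Given the history, $X_u$ and $Y_u$ have the same mean $Z_u$, namely the average of $y_u$ over the four faces of the pair. In particular $\E[Y]=\E[N]/2$.

Let $x=\eps/3$. By Cauchy--Schwarz and \eqref{eq:mgf}, given the history,
\[
\E\big[e^{\frac x2(X_u-(1+\eps)Y_u)}\big]\ \le\ \exp\Big(\frac{Z_u}2\big(e^x+e^{-x(1+\eps)}-2\big)\Big)\ \le\ 1 .
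\]
The last step holds because $e^x+e^{-x(1+\eps)}\le(1+x+x^2)+(1-x(1+\eps)+2x^2)=2$. Hence $D_2=N/2-(1+\eps)Y$ satisfies $\E[e^{\eps D_2/6}]\le1$, and Lemma~\ref{lem:over} gives
\begin{equation}\label{eq:fwd}
\E[(D_2-6\eps K)^+]\le\frac\eps d\,\E[Y].
\end{equation}

To combine the two bounds, note that $N/2=D_2+(1+\eps)D_1+(1+\eps)^2A$, and that
\[6\eps K+(1+\eps)\eps K+(1+\eps)^2\beta K\le(\beta+11\eps)K=(1-16\eps)K.\]
Therefore
\[\big(N/2-(1-16\eps)K\big)^+\le(D_2-6\eps K)^++(1+\eps)(D_1-\eps K)^+.\]
By \eqref{eq:back} and \eqref{eq:fwd}, the right-hand side has expectation at most $(3\eps/d)\,\E[N]/2$.\qed

\subsection{Proof of Lemma~\ref{lem:quota}: Quotas in Every Order}

Fix $j$ and $\ell$, and write $N=N_j(\ell)$ and $K=K_j$. We use the following consequences of $\eps\le1/500$ and $K\ge L/\eps^2$. Since $1/(5\eps)\le\rho/w\le1/(4\eps)$,
\begin{equation}\label{eq:T}
T\ge2,\qquad \frac1{40\eps}<8^T\le\frac1{4\eps},\qquad 16^T\le K .
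\end{equation}
The definitions then give $w_t\le\rho_t\le2K/16^t$ for $t\le T$. They also give $\rho_t\le16\rho_{t+1}$ for $t<T$, and $\rho_T\le8w_T$.

\para{Feasibility.} Using $2T+2\le8^T\le1/\eps\le\eps K$,
\[\sum_{t=0}^TQ_t=\rho_0+w_0+2\sum_{t=1}^Tw_t\le\rho+3w+2T+2\le K .\]

\para{Counting Rejections.} Condition on $\pi$ and on the samples of $\pi(1),\dots,\pi(h)$. Condition also on the bids of both faces of every buyer in the block, and on the order of these bids, but not on which face is real. This fixes $N$. Both faces of a buyer are evaluated in the same way, so the face coins of the block are still independent and fair.

Let $H_t$ be the number of real bids of rank less than $\rho_t$. Define $\Delta_t^+=H_t-\rho_t$. Define $\Delta_t^-=\rho_t-H_t$ if there are at least $\rho_t$ sample bids, and $\Delta_t^-=0$ otherwise. In particular $H_{T+1}=\Delta^-_{T+1}=0$. A real bid above $\ell$ can be rejected for two reasons.

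First, its class $t$ may be full. The bid has at least $\rho_{t+1}$ sample bids above it, so $N>\rho_{t+1}$. In every order, the number of rejections in this class is
\[(H_t-H_{t+1}-Q_t)^+\le(\Delta_t^+-w_t)^++(\Delta_{t+1}^--w_{t+1})^+ .\]

Second, its rank may be at least $\rho_0$. Then $N>\rho_0$. The bid lies below $\rho_0$ sample bids and $H_0$ real bids, but among the top $N$ bids. The number of such bids is at most
\[(N-\rho_0-H_0)^+\le(N-2\rho_0+w_0)^++(\Delta_0^--w_0)^+ .\]

We have $2\rho_0-w_0\ge2\rho-w-1\ge2(1-16\eps)K$. With $e_t=\E[(\Delta_t^+-w_t)^++(\Delta_t^--w_t)^+]$, it follows that
\begin{equation}\label{eq:rej}
\E[R_j(\ell)]\ \le\ (N-2(1-16\eps)K)^++\sum_{t\le T:\ N>\rho_{t+1}}e_t .
\end{equation}

\para{Bounding the Deviations.} Among the top $s$ bids, the number of real bids minus the number of sample bids is a sum of at most $s$ independent uniform signs. Indeed, a buyer contributes a sign exactly when one of her bids is among the top $s$. (If there are fewer than $s$ bids, take all of them.)

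Let $x\ge1$ be an integer. If $\Delta_t^+\ge x$, the top $2\rho_t+x$ bids include at least $\rho_t+x$ real bids, so this difference is at least $x$. If $\Delta_t^-\ge x$, the top $2\rho_t-x$ bids include at least $\rho_t$ sample bids, so the difference is at most $-x$. Hoeffding's inequality bounds both probabilities by $\exp(-x^2/(4\rho_t+2x))$. For $x\ge w_t$ this is at most $\exp(-xw_t/(6\rho_t))$, because $w_t\le\rho_t$. Summing over $x>w_t$,
\[
e_t\ \le\ \frac{12\rho_t}{w_t}\exp\Big(-\frac{w_t^2}{6\rho_t}\Big)\ \le\ \frac{12\rho_t}{w_t}\cdot\frac{e^{-4^t}}{d}.
\]
Here we used $w_t^2/(6\rho_t)\ge\frac43\cdot4^t\eps^2K\ge4^tL$.

If $t<T$ appears in \eqref{eq:rej}, then $\rho_t\le16N$. Also $1/w_t\le2^t/(4\eps K)\le2^t\eps/4$. These terms sum to at most
\[\frac{48\eps N}{d}\sum_{t\ge0}2^te^{-4^t}\ \le\ \frac{19.5\,\eps N}{d}.\]
The term $t=T$ appears only if $N\ge1$. By $\rho_T\le8w_T$ and \eqref{eq:T},
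\[e_T\le\frac{96\,e^{-4^T}}d\le\frac{\eps}{d}\cdot3840\cdot8^Te^{-4^T}\le\frac{\eps}{2d},\]
where the last step uses $T\ge2$. The sum in \eqref{eq:rej} is thus at most $20\eps N/d$. Removing the conditioning proves the lemma.\qed

\subsection{Extending to the Order-Oblivious Secretary Model}

In this model the profile $\bv$ is fixed. The algorithm picks a probability $p$ and observes each buyer independently with probability $p$. Observed buyers cannot be served, and the others arrive in adversarial order.

\begin{proof}[Proof of Corollary~\ref{cor:sec}]
Assume that $k/L$ exceeds a large constant, as otherwise there is nothing to prove. Let $q=\lceil(k/L)^{1/3}\rceil$ and $p=1/(q+1)$. Give the observed buyers color $0$, and give every other buyer an independent uniform color in $\{1,\dots,q\}$.

For each color $c\ge1$, run the algorithm of Theorem~\ref{thm:main} with $\lfloor k_j/q\rfloor$ copies of item $j$. In this run, a buyer of color $0$ has sample $v_i$ and real valuation zero. A buyer of color $c$ has sample zero and real valuation $v_i$. All other faces are zero. Given the set of buyers whose color is $0$ or $c$, this is a Game of Googol.

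The run therefore obtains a $1-O(\sqrt{Lq/k})$ fraction of the expected LP value for color $c$. For $\beta=1-(q+1)/k$ we have $\beta pk_j\le\lfloor k_j/q\rfloor$. By Lemma~\ref{lem:sub}, that value is at least $\beta p(1-O(\sqrt{Lq/k}))\LP(\bv;\bk)$. Summing over the $q$ colors, the lost fraction is $O(1/q+q/k+\sqrt{Lq/k})=O((L/k)^{1/3})$.
\end{proof}

\section{Optimality of the Rate}

The following proposition completes the proof of Theorem~\ref{thm:mph}. The single-item bound is due to \cite{HKS07}, and the construction for large $d$ follows \cite{AWY14}. We include a proof for independent buyers with known distributions.

\begin{proposition}
Let $k\ge20L$. There is an instance with $k$ copies per item, and buyers who each want one fixed set of at most $d$ items, on which every online algorithm has $\E[\ALG]\le(1-0.02\sqrt{L/k})\,\E[\OPT]$.
\end{proposition}

\begin{proof}
If $X$ is binomial with parameters $M$ and $1/2$, then for every real $y$,
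\begin{equation}\label{eq:bin}
\E|X-y|\ \ge\ \E|X-M/2|\ \ge\ \sqrt{M/12}.
\end{equation}
The first step is symmetry. The second is H\"older's inequality $\E|S|\ge(\E S^2)^{3/2}/(\E S^4)^{1/2}$, applied to a sum $S$ of $M$ uniform signs. Let $z=1+\lfloor\log_2d\rfloor$.

\emph{Case $z<16$.} Here $L\le12$, and we use a single item. First, $k$ buyers of value $1$ arrive. Then $k$ buyers arrive, each with value $2$ or $0$ with equal probability. If $X$ of them have value $2$, then $\OPT=k+X$. An algorithm that leaves $y$ copies for them obtains at most $k-y+2\min(y,X)=k+X-|X-y|$. By \eqref{eq:bin}, it loses at least $\sqrt{k/12}$ out of $3k/2$, which suffices.

\emph{Case $z\ge16$.} Here $L\le z\le1.45L$. The items are the points of $\{0,1\}^z$. Let $F_{t,b}$ be the set of points whose $t$-th coordinate is $b$, which has size $2^{z-1}\le d$. In the first phase, for each $t\le z$, there are $k$ buyers with value $1$ for $F_{t,0}$. In the second phase, for each $t$, there are $M=\lceil2k/z\rceil\ge25$ buyers, each with value $1$ for $F_{t,1}$ with probability $1/2$ and value zero otherwise. Let $X_t$ count those with value $1$, and let $X=\sum_tX_t$.

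Serving $\alpha_t$ buyers with $F_{t,0}$ and $\gamma_t$ buyers with $F_{t,1}$ is feasible exactly when $\sum_t\max(\alpha_t,\gamma_t)\le k$. Hence
\[\OPT=k+\min(k,X)=k+\tfrac12(k+X)-\tfrac12|X-k| .\]
An online algorithm chooses the $\alpha_t$ independently of the $X_t$, with $\sum_t\alpha_t\le k$. It obtains at most
\[k+\sum_t\min(\alpha_t,X_t)\le k+\tfrac12(k+X)-\tfrac12\sum_t|X_t-\alpha_t| .\]
We have $\E|X-k|\le z/2+\sqrt{zM}/2$. By \eqref{eq:bin}, the expected gap is at least
\[\frac{z\sqrt M}2\Big(\frac1{\sqrt{12}}-\frac1{2\sqrt M}-\frac1{2\sqrt z}\Big)\ge0.03\,z\sqrt M\ge0.04\sqrt{kz}.\]
Since $\OPT\le2k$ and $z\ge L$, the claim follows.
\end{proof}

\section{Open Problems and Future Directions}

We have determined the optimal loss up to a constant factor, but not the constant. Ours is large, so for moderate $k$ and realization-independent orders the factor $2$ of \cite{KN26,Opt26} remains better. The sharpest possible statement would be that, in such orders, XOS buyers admit exactly the same single-sample ratio as a single item for every $k$. This holds for $k=1$, and we do not know whether it holds in general. Our results also leave open the regime $k\ll\log d$. Finally, our algorithm is not truthful, since a buyer may lose part of her tentative bundle. It would be interesting to know how much supply a truthful single-sample mechanism needs in order to be nearly optimal.

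\appendix
\section{Small Supply}

For completeness, we give a constant ratio that holds in every order. The argument is a variant of those in \cite{DKLRS24,CD26a} and is not new in substance.

\begin{proposition}\label{prop:small}
For XOS buyers and any supply, there is a polynomial-time $24$-competitive algorithm in the Game of Googol model.
\end{proposition}

\begin{proof}
Treat the copies (at most $n$ per item) as distinct items. Valuations remain XOS, and a demand query is answered by offering the cheapest copy of each item. Declare each buyer \emph{training} or \emph{live} by a fair coin.

Let $p_j^{(i)}$ be the largest bid on $j$ by a sample of a training buyer $i'<i$, or zero if there is none. Each face of buyer $i$ takes a demand set at prices $p^{(i)}$ and bids its XOS scores. These are at least the prices, as otherwise dropping an item would increase utility. Item $j$ goes to the first arriving live buyer whose real bid is above all sample bids of live buyers, with ties broken as before. The welfare is at least the sum of the accepted bids.

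Let $P=\sum_jp_j^{(n+1)}$, and let $U_i$ be the utility of $v_i$ at prices $p^{(i)}$. A training sample raises the sum of the prices by its utility, so $\E[P]=\frac12\sum_i\E[U_i]$. Prices only increase, so $\sum_iU_i\ge\OPT-P$. Hence $\E[P]\ge\E[\OPT]/3$.

Fix $j$ and $\ell$. Consider the lowest-indexed buyer who is either training with a sample bid above $\ell$, or live with a real bid above $\ell$. The two cases are equally likely, and such a buyer exists whenever $p_j^{(n+1)}>\ell$. Integrating over $\ell$, the highest live real bid on $j$ has expectation at least $\E[p_j^{(n+1)}]/2$.

Finally, condition on the roles, the training samples, and the bids of both faces of the live buyers. With probability at least $1/4$, the highest of the live bids on $j$ is real and the next one, if any, is a sample bid. The highest bid is then accepted in every order. Thus $\E[\ALG]\ge\E[P]/8\ge\E[\OPT]/24$.
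\end{proof}

\end{document}
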